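\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\BBE}{\mathbb{E}}
\newcommand{\BBP}{\mathbb{P}}
\newcommand{\BBF}{\mathbb{F}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\mi}{\mathbf{I}}
\newcommand{\score}{\operatorname{sc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ber}{\operatorname{Ber}}

\title{The quasi-polynomial growth of the chromatic generalized Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fix $q\ge 2$, and let $n$ be the largest integer for which the edges of $K_n$ can be colored with $r$ colors so that any $q$ color classes together have chromatic number less than $2^q$. Lee and Tran proved that $\log n=O(r^{1-1/q}\log^q r)$, and Conlon, Fox, Lee, and Sudakov proved that $\log n=\Omega(\log^2 r)$. We show that $\log n=(\log r)^{3+o(1)}$. More precisely, $\log n$ is $O(\log^3 r)$ and $\Omega(\log^3 r/\log\log r)$.
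\end{abstract}

\section{Introduction}

By Ramsey's theorem, every $r$-coloring of the edges of a sufficiently large complete graph contains a monochromatic $K_p$. One may instead ask only for a copy of $K_p$ with few colors. The {\em generalized Ramsey number} $F(r,p,q)$ is the least $n$ such that every $r$-coloring of the edges of $K_n$ contains a $K_p$ with fewer than $q$ colors. This function goes back to Erd\H{o}s and Shelah, and since the work of Erd\H{o}s and Gy\'arf\'as \cite{ErGy} a central problem has been to understand how its growth in $r$ changes with $q$. For instance, $F(r,p,p)$ is polynomial in $r$ while $F(r,p,p-1)$ is not. The latter was shown by Mubayi \cite{Mubayi} for $p=4$ and by Conlon, Fox, Lee, and Sudakov \cite{CoFoLeSu1} in general.

In their work on the grid Ramsey problem, Conlon, Fox, Lee, and Sudakov \cite{CoFoLeSu} were led to a variant in which the chromatic number takes the place of the clique number.

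\begin{dfn}
An edge-coloring of $K_n$ is a \emph{chromatic-$(p,q)$-coloring} if every union of at most $q-1$ color classes has chromatic number at most $p-1$. Let $F_\chi(r,p,q)$ be the least $n$ for which $K_n$ has no chromatic-$(p,q)$-coloring with $r$ colors.
\end{dfn}

If a pair of vectors in $\{0,1\}^r$ is colored by the first coordinate in which they differ, then any $q$ color classes form a $2^q$-colorable graph. Hence $F_\chi(r,2^q+1,q+1)>2^r$. Conlon, Fox, Lee, and Sudakov asked whether the growth stops being exponential as soon as $2^q+1$ is replaced by $2^q$. For $q=2$ they proved that
\[
 e^{\Omega(\log^2 r)}\le F_\chi(r,4,3)\le e^{O(\sqrt{r\log r})},
\]
and their construction gives the same lower bound for all $q\ge2$. Lee and Tran \cite{LeTr} answered the question by showing that, for each fixed $q \ge 2$,
\[
 F_\chi(r,2^q,q+1)\le e^{O(r^{1-1/q}\log^q r)}.
\]
To our knowledge these are the best bounds in the literature. They leave open whether $\log F_\chi(r,2^q,q+1)$ grows like a power of $r$ or like a power of $\log r$. We show that it is a power of $\log r$, and that the power is $3$ for every $q$.

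\begin{thm}\label{thm:main}
There is a constant $c>0$, and for every $q\ge2$ a constant $C_q$, such that for all sufficiently large $r$,
\[
 \exp\left(\frac{c\log^3 r}{\log\log r}\right)\le F_\chi(r,2^q,q+1)\le \exp\left(C_q\log^3 r\right).
\]
\end{thm}

The two exponents differ by a factor of order $\log\log r$, which we have not been able to remove. The upper bound holds under the weaker assumption that any $q$ color classes have {\em fractional} chromatic number at most $2^q-\varepsilon$, for a fixed $\varepsilon>0$ (Theorem~\ref{thm:upper}).

Theorem~\ref{thm:main} shows that no function $F_\chi(\cdot,p,q)$ has growth intermediate between quasi-polynomial and exponential. Indeed, fix $p\ge3$ and $q\ge2$, and let $2^{d-1}<p\le 2^d$. If $q\le d$, then $F_\chi(r,p,q)>2^r$ by the coloring above. If $q>d$, then $F_\chi(r,p,q)\le F_\chi(r,2^d,d+1)\le e^{O(\log^3 r)}$.

The upper bounds in \cite{CoFoLeSu, LeTr} use dense pairs to find a subset on which many colors are absent or sparse. We proceed differently, and show that one can lower $q$ by one, and nearly halve the fractional chromatic number, by passing to a subset of density $e^{-O(\log^3 r)}$. The plan comes from learning theory. We construct a leave-one-out predictor, in the spirit of Haussler, Littlestone, and Warmuth \cite{HaLiWa}, and amplify it by the boosting method of Freund and Schapire \cite{FrSc}. Boosting was used in a similar way for sample compression by Moran and Yehudayoff \cite{MoYe}, and for partial concept classes by Alon, Hanneke, Holzman, and Moran \cite{AlHaHoMo}.

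For the lower bound, we construct a very large tournament that is a union of few directed complete bipartite graphs, and feed it into a variant of Mubayi's product coloring \cite{Mubayi}. The tournament is a relative of the counterexamples to the Alon--Saks--Seymour conjecture due to Balodis, Ben-David, G\"o\"os, Jain, and Kothari \cite{BaBeGoJaKo} and Pabbaraju \cite{Pabbaraju}. The difference is that our bipartite graphs may overlap, but have to cover every pair of vertices.

Section~\ref{sec:pre} collects some facts about fractional colorings and about predicting random bits. We prove the upper bound in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:remark} discusses the remaining gap.

\medskip

\noindent\textbf{Notation}. Logarithms are natural, and all random variables take finitely many values. We write $\ent$ for entropy, $\mi$ for mutual information, and $D(\cdot\|\cdot)$ for relative entropy; see \cite{CoTh} for their basic properties. The Bernoulli distribution with mean $u$ is $\Ber(u)$. For a sequence $b$, we write $b_{<j}=(b_1,\ldots,b_{j-1})$, and $b_{-j}$ for $b$ with its $j$-th term deleted. For a $0/1$ vector $b$, we let $|b|=\sum_j b_j$.

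\section{Preliminaries}\label{sec:pre}

Let $\rho\in(0,1]$ be rational. A {\em $\rho$-cover} of a graph is a sequence $U_1,\ldots,U_p$ of independent sets, possibly empty or repeated, such that each vertex lies in exactly $\rho p$ of them. If each vertex lies in at least $\rho p$ of the sets, then we obtain a $\rho$-cover by repeating the sequence and deleting vertices from some sets. Thus a graph has a $\rho$-cover exactly when its fractional chromatic number is at most $1/\rho$. In particular, a $k$-colorable graph has a $\frac1k$-cover, and a graph with a $\rho$-cover for some $\rho>\frac12$ has no edges.

We will use the following form of Markov's inequality. If $X\le1$ and $\beta\ge0$, then
\begin{equation}\label{eq:markov}
 \BBP(X\ge\beta)\ge \BBE X-\beta .
\end{equation}

Define the {\em score} of a prediction $v\in[0,1]$ for a bit $b$ as
\[
 \score(v,b)=2vb-v^2\in[-1,1].
\]
Suppose that $b$ is a random bit, $W$ is a random variable, and $u=\BBP(b=1\mid W)$. For each prediction $v$ that is a function of $W$, we have $\BBE\score(v,b)=\BBE u^2-\BBE(u-v)^2$. Hence
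\begin{equation}\label{eq:score}
 \BBE\score(v,b)\le \BBE u^2=\BBE\score(u,b).
\end{equation}
For a random vector $b\in\{0,1\}^m$, define
\[
 \Pi(b\mid W)=\sum_{j=1}^m\BBE\Big[\BBP(b_j=1\mid W,b_{<j})^2\Big].
\]
By \eqref{eq:score}, this is the largest expected total score of someone who knows $W$ and predicts the bits of $b$ one after another. Our first lemma says that a small amount of extra information is of little help in this task.

\begin{lem}\label{lem:advice}
For every random variable $T$, we have $\Pi(b\mid W,T)\le \Pi(b\mid W)+\frac12\ent(T)$.
\end{lem}
\begin{proof}
Let $u_j=\BBP(b_j=1\mid W,b_{<j})$ and $u_j'=\BBP(b_j=1\mid W,T,b_{<j})$. Since $u_j=\BBE[u_j'\mid W,b_{<j}]$, Pinsker's inequality gives
\[
 \BBE (u_j')^2-\BBE u_j^2=\BBE(u_j'-u_j)^2\le\tfrac12\BBE D\big(\Ber(u_j')\,\|\,\Ber(u_j)\big)=\tfrac12\mi(b_j;T\mid W,b_{<j}).
\]
By the chain rule, the right-hand sides sum to $\frac12\mi(b;T\mid W)\le\frac12\ent(T)$.
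\end{proof}

The second lemma says that two nearly independent vectors can have disjoint supports only if they are predictable.

\begin{lem}\label{lem:disjoint}
Let $a,b\in\{0,1\}^t$ be random vectors such that $a_jb_j=0$ for all $j$, and let $W$ be a random variable. Then
\[
 \Pi(a\mid W)+\Pi(b\mid W)\ge\frac{(\BBE|a|+\BBE|b|)^2}{t}-2\,\mi(a;b\mid W).
\]
\end{lem}
\begin{proof}
Let $u_j=\BBP(a_j=1\mid W,a_{<j})$ and $v_j=\BBP(b_j=1\mid W,b_{<j})$, and let $\nu_j$ be the distribution of $(a_j,b_j)$ given $(W,a_{<j},b_{<j})$. The chain rule for relative entropy gives
\[
 \mi(a;b\mid W)=\sum_j\BBE D\big(\nu_j\,\|\,\Ber(u_j)\times\Ber(v_j)\big).
\]
If $\nu$ is supported on a set $A$, then $D(\nu\|\mu)\ge-\log\mu(A)$. As $\nu_j$ gives no mass to $(1,1)$, the $j$-th relative entropy above is at least $-\log(1-u_jv_j)\ge u_jv_j$. Therefore
\[
 \sum_j\BBE(u_j^2+v_j^2)\ge\sum_j\BBE(u_j+v_j)^2-2\,\mi(a;b\mid W).
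\]
Since $\sum_j\BBE(u_j+v_j)=\BBE|a|+\BBE|b|$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Upper bound on $F_\chi(r,2^q,q+1)$}\label{sec:upper}

The three lemmas of this section share the following setting. The edges of the complete graph on a nonempty set $V$ are partitioned into color classes $G_1,\ldots,G_r$. We are also given graphs $H_1,\ldots,H_N$ on $V$, where $N\ge r\ge2$, and a rational number $\rho\in(0,\frac12]$ such that
\begin{equation}\label{eq:setting}
 G_c\cup H_i\text{ has a $\rho$-cover for all $c\in[r]$ and $i\in[N]$.}
\end{equation}
Our aim is to find a large subset of $V$ on which every $H_i$ has a $\rho'$-cover, where $\rho'$ is almost $2\rho$. In the application, the graphs $H_i$ are the unions of $q-1$ color classes.

\subsection{A predictable color}

Fix a $\rho$-cover $U(c,i,1),\ldots,U(c,i,p)$ of each graph $G_c\cup H_i$. By repeating sets, we may use the same $p$ for all $c$ and $i$. Let $\Omega=[N]\times[p]$. For $x\in V$ and $\omega=(i,\ell)\in\Omega$, put $f_c(x,\omega)=1$ if $x\in U(c,i,\ell)$, and $f_c(x,\omega)=0$ otherwise.

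Suppose that each vertex $x$ is assigned a probability distribution $\kappa_x$ on $[N]$. An {\em $m$-sample} $(x,\vec\omega)$ consists of a uniformly random vertex $x$ and a sequence $\vec\omega=(\omega_1,\ldots,\omega_m)$ with $\omega_j=(i_j,\ell_j)$. Given $x$, all of the $i_j$ and $\ell_j$ are independent, each $i_j$ has distribution $\kappa_x$, and each $\ell_j$ is uniform in $[p]$. For a fixed color $c$, the bits $f_c(x,\omega_j)$ are then independent and have mean $\rho$.

\begin{dfn}
A \emph{forecaster} of length $t$ consists of a color $c$ and functions $g_j:\Omega^t\times\{0,1\}^{j-1}\to[0,1]$ for $j\in[t]$. Its score on $(x,\vec\omega)\in V\times\Omega^t$ is $\sum_j\score\big(g_j(\vec\omega,b_{<j}),b_j\big)$, where $b_j=f_c(x,\omega_j)$.
\end{dfn}

The forecaster that always predicts $\rho$ has expected score $\rho^2t$. The next lemma provides one that scores almost twice as much with non-negligible probability.

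\begin{lem}\label{lem:forecast}
Suppose that $0<\delta\le\rho^2/10$, $t\ge\delta^{-2}\log(r/\delta)$, and $|V|\ge N^t/\delta$. Then there is a forecaster whose score on a $t$-sample is at least $(2\rho^2-6\delta)t$ with probability at least $\delta/r$.
\end{lem}
\begin{proof}
Take a $t$-sample $(x,\vec\omega)$, and let $y$ be such that $x$ and $y$ are independent and identically distributed given $\vec\omega$. Summing over the possible values $\vec w$ of $\vec\omega$, we have
\[
 \BBP(x=y)\le\sum_{\vec w}\max_{v\in V}\BBP(x=v,\ \vec\omega=\vec w)\le (Np)^t\cdot\frac{1}{p^t|V|}\le\delta .
\]
Let $\gamma$ be the color of the edge $xy$. If $x=y$, we set $\gamma=0$, and we let $f_0$ be identically zero. Define $W=(\vec\omega,\gamma)$, $a_j=f_\gamma(x,\omega_j)$, and $b_j=f_\gamma(y,\omega_j)$. The sets $U(c,i,\ell)$ contain no edge of color $c$, so $a_jb_j=0$ for all $j$. Moreover,
\[
 \mi(a;b\mid W)\le \mi(x;y\mid\vec\omega,\gamma)\le \mi(x;y\mid\vec\omega)+\ent(\gamma)\le\log(r+1)\le\delta t .
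\]

By Hoeffding's inequality, each fixed $c\in[r]$ satisfies $\sum_jf_c(x,\omega_j)<(\rho-\delta)t$ with probability at most $e^{-2\delta^2t}\le\delta/r$. Hence $|a|\ge(\rho-\delta)t$ with probability at least $1-2\delta$, and so $\BBE|a|\ge(\rho-2\delta)t$. The pairs $(a,W)$ and $(b,W)$ have the same distribution. Lemma~\ref{lem:disjoint} therefore gives
\[
 \Pi(a\mid W)\ge2(\rho-2\delta)^2t-\delta t\ge(2\rho^2-5\delta)t .
\]

Let $u_j=\BBP(a_j=1\mid W,a_{<j})$ and $X=\frac1t\sum_j\score(u_j,a_j)$. Then $\BBE X\ge2\rho^2-5\delta$, so by \eqref{eq:markov} we have $X\ge2\rho^2-6\delta$ with probability at least $\delta$. This event does not occur when $\gamma=0$, since then $X=0$. Thus for some $c\in[r]$, it occurs together with $\gamma=c$ with probability at least $\delta/r$. The desired forecaster has color $c$ and predicts $\BBP(a_j=1\mid\vec\omega,\gamma=c,a_{<j})$, or $0$ where this is undefined.
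\end{proof}

\subsection{Halving the fractional chromatic number}

We now turn the forecaster into a choice of one independent set for each graph $H_i$. We would like to hide one term of the sample and replace it by a fresh one. The difficulty is that the forecaster is only known to succeed on a rare event, which may depend on every term. We get around this by slightly enlarging the sample, so that most terms become dispensable.

\begin{lem}\label{lem:weak}
For every $\beta\in(0,2\rho)$ there is a constant $C=C(\rho,\beta)$ with the following property. For every choice of distributions $\kappa_x$, there are sets $J_1,\ldots,J_N\subseteq V$, with $J_i$ independent in $H_i$, such that at least $e^{-C\log r\log N}|V|$ vertices $x$ satisfy
\begin{equation}\label{eq:served}
 \kappa_x\big(\{i: x\in J_i\}\big)\ge\beta .
\end{equation}
\end{lem}
\begin{proof}
Say that the family $(J_i)$ {\em serves} $x$ if \eqref{eq:served} holds. Let $\delta=\min\{\rho^2/10,\ \rho(2\rho-\beta)/11\}$, and fix an integer $A\ge1/\delta$ with $\log(e(A+1))\le\delta A$. Define
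\[
 h=\lceil\delta^{-1}\log(r/\delta)\rceil\qquad\text{and}\qquad t=Ah .
\]
Then $t\ge\delta^{-2}\log(r/\delta)$ and $t=O(\log r)$, where implied constants depend only on $\rho$ and $\beta$. If $|V|<N^t/\delta$, then it is enough to serve a single vertex $x$, and we take $J_i=\{x\}$ for all $i$. So we may assume that Lemma~\ref{lem:forecast} applies. Fix the forecaster that it provides, and let $c$ be its color.

\medskip

\noindent{\bf Step 1: enlarging the sample.} Consider an $m$-sample $(x,\vec\omega)$ with $m\ge t$. Call a $t$-element set $T\subseteq[m]$ {\em good} if the forecaster scores at least $(2\rho^2-6\delta)t$ on $(x,(\omega_j)_{j\in T})$, the indices being taken in increasing order. Let $\pi_m$ be the probability that a good set exists. Then $\delta/r\le\pi_t\le\pi_{t+1}\le\cdots\le\pi_{t+h}\le1$, so we can fix $m$ with $t<m\le t+h$ and
\[
 \pi_{m-1}/\pi_m\ge(\delta/r)^{1/h}\ge e^{-\delta}\ge1-\delta .
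\]
Note that $m\le(1+\delta)t$ and $\binom mt\le\binom{t+h}{h}\le(e(A+1))^h\le e^{\delta t}$.

Let $E$ be the event that a good set exists, and let $b_j=f_c(x,\omega_j)$. For the rest of this step we condition on $E$, and we let $T$ be the lexicographically first good set. Someone who knows $\vec\omega$ and $T$ can follow the forecaster at the indices in $T$ and predict $0$ elsewhere. Hence $\Pi(b\mid\vec\omega,T)\ge(2\rho^2-6\delta)t$. Since $\ent(T)\le\delta t$, Lemma~\ref{lem:advice} gives $\Pi(b\mid\vec\omega)\ge(2\rho^2-7\delta)t$. By \eqref{eq:score}, there are therefore an index $j\in[m]$ and a prediction $v=v(\vec\omega,b_{<j})\in[0,1]$ with
\begin{equation}\label{eq:onebit}
 \BBE\big[\score(v,b_j)\mid E\big]\ge(2\rho^2-7\delta)\frac tm\ge2\rho^2-8\delta .
\end{equation}

\medskip

\noindent{\bf Step 2: leaving one term out.} Let $E'\subseteq E$ be the event that some good set avoids $j$. Write $\BBP'$ and $\BBE'$ for probability and expectation conditional on $E'$. We have $\BBP(E')=\pi_{m-1}\ge(1-\delta)\BBP(E)$. As scores lie in $[-1,1]$, it follows from \eqref{eq:onebit} that
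\[
 \BBE'\score(v,b_j)\ge2\rho^2-10\delta .
\]
Let $Z=(\vec\omega_{-j},b_{<j})$, so that $v$ is a function of $(Z,\omega_j)$. Both $E'$ and $Z$ are determined by $(x,\vec\omega_{-j})$. Consequently, under $\BBP'$ and given $(x,Z)$, the variables $i_j$ and $\ell_j$ are still independent, with $i_j$ distributed according to $\kappa_x$ and $\ell_j$ uniform. Define
\[
 w(z,i,\ell)=\BBP'\big(x\in U(c,i,\ell)\mid Z=z,\ i_j=i\big).
\]
Then $\BBP'(b_j=1\mid Z,\omega_j)=w(Z,i_j,\ell_j)$. Also $\frac1p\sum_\ell w(z,i,\ell)=\rho$ by the definition of a $\rho$-cover. Using \eqref{eq:score} and then averaging over $\ell_j$, we obtain
\begin{equation}\label{eq:max}
 2\rho^2-10\delta\le\BBE'\big[w(Z,i_j,\ell_j)^2\big]\le\rho\,\BBE'\Big[\max_\ell w(Z,i_j,\ell)\Big].
\end{equation}

\medskip

\noindent{\bf Step 3: choosing the sets.} Let $J_i^z=U(c,i,\ell)$, where $\ell$ maximizes $w(z,i,\ell)$, and let $J_i^z=\emptyset$ if $w(z,i,\cdot)$ is undefined. This set is independent in $H_i$. By \eqref{eq:max} and the choice of $\delta$,
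\[
 \BBE'\Big[\kappa_x\big(\{i:x\in J_i^Z\}\big)\Big]=\BBP'\big(x\in J_{i_j}^Z\big)\ge2\rho-\frac{10\delta}{\rho}\ge\beta+\delta .
\]
By \eqref{eq:markov}, the family $(J_i^Z)$ serves $x$ with $\BBP'$-probability at least $\delta$. Without conditioning on $E'$, this probability is at least $\delta\pi_{m-1}\ge\delta^2/r$.

Fix a value of $(\ell_1,\ldots,\ell_m)$ given which the probability remains at least $\delta^2/r$. The vertex $x$ is still uniformly distributed, and $Z$ now takes at most $(2N)^m$ values. So for one of these values $z$, the family $(J_i^z)$ serves at least $\delta^2r^{-1}(2N)^{-m}|V|$ vertices. Since $m=O(\log r)$, the lemma follows.
\end{proof}

We apply Lemma~\ref{lem:weak} repeatedly. In each round, a vertex puts most of its weight on the graphs $H_i$ in which it has so far been covered least often.

\begin{lem}\label{lem:halving}
For every rational $\rho'\in(0,2\rho)$ there is a constant $C=C(\rho,\rho')$ with the following property. There is a set $S\subseteq V$ with $|S|\ge e^{-C\log r\log^2N}|V|$ such that $H_i[S]$ has a $\rho'$-cover for every $i\in[N]$.
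\end{lem}
\begin{proof}
Fix $\beta\in(\rho',2\rho)$, and let $\eta=\beta-\rho'$ and $K=\lceil2\eta^{-2}\log N\rceil$. We construct nonempty sets $V=S_0\supseteq S_1\supseteq\cdots\supseteq S_K$, together with independent sets $J_{i,1},\ldots,J_{i,K}$ of each $H_i$. After $k$ rounds, let $n_k(x,i)$ be the number of the sets $J_{i,1},\ldots,J_{i,k}$ containing $x$, and put
\[
 \Phi_k(x)=\sum_{i=1}^Ne^{-\eta n_k(x,i)} .
\]
Condition \eqref{eq:setting} is inherited by subsets of $V$. We may thus apply Lemma~\ref{lem:weak} on $S_k$ with $\kappa_x(i)=e^{-\eta n_k(x,i)}/\Phi_k(x)$. Let $(J_{i,k+1})$ be the resulting family, and let $S_{k+1}$ be the set of vertices that it serves. For $x\in S_{k+1}$, the inequality $1-e^{-\eta}\ge\eta-\eta^2/2$ gives
\[
 \frac{\Phi_{k+1}(x)}{\Phi_k(x)}\le1-\beta(1-e^{-\eta})\le e^{-\eta\beta+\eta^2/2}=e^{-\eta\rho'-\eta^2/2}.
\]
Hence for all $x\in S_K$ and $i\in[N]$,
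\[
 e^{-\eta n_K(x,i)}\le\Phi_K(x)\le Ne^{-\eta\rho'K-\eta^2K/2}\le e^{-\eta\rho'K}.
\]
So $n_K(x,i)\ge\rho'K$, and every $H_i[S_K]$ has a $\rho'$-cover. Each of the $K=O(\log N)$ rounds keeps at least an $e^{-O(\log r\log N)}$ fraction of the vertices, so $S=S_K$ is large enough.
\end{proof}

The upper bound in Theorem~\ref{thm:main} is the case $\rho=1/(2^q-1)$ of the following theorem.

\begin{thm}\label{thm:upper}
Let $q\ge2$, and let $\rho\in(2^{-q},1]$ be rational. There is a constant $C=C(q,\rho)$ such that the following holds for all $r\ge2$. If the edges of $K_n$ are colored with $r$ colors and every union of at most $q$ color classes has a $\rho$-cover, then $n\le e^{C\log^3r}$.
\end{thm}
\begin{proof}
Choose rational numbers $1<\lambda_1<\cdots<\lambda_q=\min\{2^q\rho,2\}$, and let $\rho_k=\lambda_k2^{-k}$. Then $\rho_q\le\rho$ and $\rho_1>\frac12$. For $k\ge2$, we have $\rho_k\le\frac12$ and $\rho_{k-1}<2\rho_k$.

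We find vertex sets $V_q\supseteq V_{q-1}\supseteq\cdots\supseteq V_1$ such that, on $V_k$, every union of at most $k$ color classes has a $\rho_k$-cover. Let $V_q$ be the whole vertex set. Given $V_k$ with $k\ge2$, let $N=r^{k-1}$, and let $H_1,\ldots,H_N$ be the graphs $G_{c_1}\cup\cdots\cup G_{c_{k-1}}$ restricted to $V_k$, for $(c_1,\ldots,c_{k-1})\in[r]^{k-1}$. Then \eqref{eq:setting} holds on $V_k$ with $\rho_k$ in place of $\rho$. Lemma~\ref{lem:halving}, with $\rho'=\rho_{k-1}$, gives a suitable set $V_{k-1}$ of size at least $e^{-O(\log^3r)}|V_k|$.

Since $\rho_1>\frac12$, no color class has an edge inside $V_1$. Therefore $e^{-O(\log^3r)}n\le|V_1|\le1$.
\end{proof}

\section{Lower bound on $F_\chi(r,2^q,q+1)$}\label{sec:lower}

\subsection{Tournaments covered by few bicliques}

\begin{dfn}
A \emph{biclique} in a tournament is a pair $(A,B)$ of disjoint vertex sets such that $x\to y$ for all $x\in A$ and $y\in B$. A family of bicliques \emph{covers} the tournament if for every arc $x\to y$, some member $(A,B)$ has $x\in A$ and $y\in B$.
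\end{dfn}

A natural way to orient a pair of strings is to compare them at the first position where they differ. But a proof that a given position is the first one involves the whole common prefix, and this leads to many bicliques. We instead compare the strings at the {\em last} differing position at which a short fingerprint of their prefixes agrees. One nonzero polynomial rules out most later positions, and the few exceptions can be checked individually. Similar ways of handling a few exceptions appear in \cite{AlBeShTa, BaBeGoJaKo}.

\begin{lem}\label{lem:tournament}
For every integer $s\ge2$, there is a tournament with at least $s^{2s^2}$ vertices that is covered by at most $s^{30s}$ bicliques.
\end{lem}
\begin{proof}
Let $\BBF$ be a field whose order is a power of two with $s^2\le|\BBF|<2s^2$. Fix an arbitrary linear order on $\BBF$, and distinct elements $\alpha_{ij}\in\BBF$ for $(i,j)\in[s]^2$. The vertices are the $s\times s$ matrices over $\BBF$, of which there are at least $s^{2s^2}$. To the $i$-th row of a matrix $x$ we associate the polynomial $x_i(z)=\sum_{j=1}^sx_{ij}z^{j-1}$.

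Say that a position $(i,j)$ is {\em critical} for a pair of distinct matrices $x,y$ if
\[
 x_{ij}\ne y_{ij}\qquad\text{and}\qquad x_h(\alpha_{ij})=y_h(\alpha_{ij})\ \text{ for all }h<i .
\]
The first row in which $x$ and $y$ differ contains a critical position. Let $(i^*,j^*)$ be the lexicographically last critical position, and put $x\to y$ if $x_{i^*j^*}<y_{i^*j^*}$. Criticality is symmetric in $x$ and $y$, so this defines a tournament.

A {\em query} is one of the functions $x\mapsto x_{ij}$ or $x\mapsto x_h(\alpha_{ij})$. There are at most $2s^3$ queries. Fix an arc $x\to y$, with last critical position $(i^*,j^*)$, and let $k\le i^*$ be the first row in which $x$ and $y$ differ. Call a position $(i,j)$ {\em exceptional} if it comes after $(i^*,j^*)$ and $x_k(\alpha_{ij})=y_k(\alpha_{ij})$. The polynomial $x_k-y_k$ is nonzero and has degree less than $s$, so there are fewer than $s$ exceptional positions. Form a list of at most $3s$ queries as follows.
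\begin{enumerate}
\item[(i)] Take the $s$ entries of row $k$.
\item[(ii)] Take the entry at $(i^*,j^*)$, and the values at $\alpha_{i^*j^*}$ of the first $i^*-1$ row polynomials.
\item[(iii)] For each exceptional position $(i,j)$, take one query showing that it is not critical. This is the entry at $(i,j)$ if $x_{ij}=y_{ij}$. Otherwise, it is the value at $\alpha_{ij}$ of a row $h<i$ with $x_h(\alpha_{ij})\ne y_h(\alpha_{ij})$.
\end{enumerate}
Let $A$ be the set of matrices that agree with $x$ on all of these queries, and let $B$ be the set of matrices that agree with $y$ on all of them. The sets are disjoint by (ii).

We claim that $(A,B)$ is a biclique. Let $x'\in A$ and $y'\in B$. By (ii), the position $(i^*,j^*)$ is critical for $x',y'$, and $x'_{i^*j^*}<y'_{i^*j^*}$. It remains to check that no later position $(i,j)$ is critical for $x',y'$. Such a position has $i\ge k$, and it is not critical for $x,y$. If it is exceptional, then we are done by (iii). If $i=k$, then $x_{ij}=y_{ij}$, because $x$ and $y$ agree in all earlier rows, and so $x'_{ij}=y'_{ij}$ by (i). If $i>k$ and the position is not exceptional, then $x'_k(\alpha_{ij})\ne y'_k(\alpha_{ij})$ by (i). This proves the claim.

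Each biclique obtained in this way is determined by a list of $3s$ queries, with repetitions allowed, and two answers to each query. Hence their number is at most $(2s^3|\BBF|^2)^{3s}\le(8s^7)^{3s}\le s^{30s}$.
\end{proof}

\subsection{The coloring}

Mubayi's coloring records the set of coordinates in which two vectors differ, and the two entries in the first such coordinate. We record in addition the direction of each difference. This allows us to replace the two entries by a biclique containing them.

\begin{lem}\label{lem:product}
Suppose that a tournament on $n_0$ vertices is covered by $m$ bicliques. Then for every $t\ge1$, the complete graph on $n_0^t$ vertices has an edge-coloring with at most $3^tm$ colors in which each color class is bipartite and each union of two color classes is $3$-colorable.
\end{lem}
\begin{proof}
Let $X$ be the vertex set of the tournament. For $u,v\in X$, let $\sgn(u,v)$ be $+$, $-$, or $0$ according as $u\to v$, $v\to u$, or $u=v$. Consider two distinct vectors $x,y\in X^t$. Let $j$ be the first coordinate in which they differ, and name them so that $x_j\to y_j$. Give the edge $xy$ the color $(\sigma,A,B)$, where $\sigma=(\sgn(x_i,y_i))_{i\in[t]}$ and $(A,B)$ is a biclique of the cover with $x_j\in A$ and $y_j\in B$. The color determines $j$, which we call its {\em leading coordinate}. Each edge of this color has exactly one endpoint whose $j$-th coordinate is in $A$, so the color class is bipartite.

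Now let $c=(\sigma,A,B)$ and $c'=(\sigma',A',B')$ be two colors, with leading coordinates $j\le j'$.

\medskip

\noindent{\bf Case 1}. $j=j'$.

If $u\in A\cap B'$ and $v\in A'\cap B$, then both $u\to v$ and $v\to u$, which is impossible. By symmetry, we may assume that $A'\cap B=\emptyset$. Partition the vertices into $\{x:x_j\in B\}$, $\{x:x_j\in A'\}$, and the rest. Each edge of color $c$ has exactly one endpoint in the first part, and each edge of color $c'$ has exactly one endpoint in the second. So this is a proper $3$-coloring.

\medskip

\noindent{\bf Case 2}. $j<j'$.

Let $P=\{x:x_j\in A\}$ and $Q=X^t\setminus P$. Each edge of color $c$ joins some $x\in P$ to some $y\in Q$ with $\sgn(x_{j'},y_{j'})=\sigma_{j'}$. Each edge of color $c'$ lies inside $P$ or inside $Q$, since its endpoints agree in coordinate $j$. Let $(Y,Y')=(B',A')$ if $\sigma_{j'}=+$, and $(Y,Y')=(A',B')$ otherwise. Then $\sgn(u,v)\ne\sigma_{j'}$ for all $u\in Y$ and $v\in Y'$. Hence the set
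\[
 Z=\{x\in P:x_{j'}\in Y\}\cup\{y\in Q:y_{j'}\in Y'\}
\]
contains no edge of color $c$. Each edge of color $c'$ has exactly one endpoint in $Z$. Therefore $Z$, $P\setminus Z$, and $Q\setminus Z$ form a proper $3$-coloring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the lower bound remains. For large $r$, let
\[
 s=\left\lfloor\frac{\log r}{60\log\log r}\right\rfloor\qquad\text{and}\qquad t=\left\lfloor\frac{\log r}{2\log3}\right\rfloor ,
\]
so that $s^{30s}\le\sqrt r$ and $3^t\le\sqrt r$. Lemmas~\ref{lem:tournament} and~\ref{lem:product} give a coloring of $K_n$ with at most $r$ colors, where
\[
 \log n\ge2ts^2\log s=\Omega\left(\frac{\log^3r}{\log\log r}\right).
\]
The chromatic number of a union of graphs is at most the product of their chromatic numbers. So for every $q\ge2$, any $q$ color classes together have chromatic number at most $3\cdot2^{q-2}\le2^q-1$. Thus $F_\chi(r,2^q,q+1)>n$.
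\end{proof}

\section{Remarks}\label{sec:remark}

It remains to decide whether the factor $\log\log r$ in Theorem~\ref{thm:main} is necessary. Let $\tau(m)$ be the largest number of vertices in a tournament covered by $m$ bicliques. Lemma~\ref{lem:tournament} gives a lower bound on $\tau(m)$. Lemma~\ref{lem:product} with $t=\lceil\log m\rceil$, combined with Theorem~\ref{thm:upper}, gives an upper bound. Together they read
\[
 \Omega\left(\frac{\log^2m}{\log\log m}\right)\le\log\tau(m)\le O(\log^2m).
\]
The loss in Lemma~\ref{lem:tournament} comes from having to specify up to $s-1$ exceptional positions among $s^2$, at a cost of order $\log s$ bits each.

\begin{ques}
Is $\log\tau(m)=\Theta(\log^2m)$?
\end{ques}

By Lemma~\ref{lem:product}, a positive answer would give $F_\chi(r,2^q,q+1)=e^{\Theta(\log^3r)}$ for every fixed $q\ge2$. Conversely, any improvement of the upper bound in Theorem~\ref{thm:main} to $e^{o(\log^3r)}$, even for one value of $q$, would give a negative answer.

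\end{document}
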